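\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Sk{\mathcal S}
\def\ML{\mathcal{ML}}
\def\Tr{\operatorname{Tr}}
\def\hgt{\operatorname{ht}}
\def\mult{\operatorname{mult}}
\def\<{\langle}
\def\>{\rangle}

\title{Theta functions and the atomic basis of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed oriented surface of genus at least two, we construct quantum traces and a scattering diagram on the space of measured laminations, with explicit wall functions. We prove that the bracelets are its theta functions and that they form the atomic basis of the skein algebra.
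\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Atomic bases}
A basis of a cluster algebra is \emph{atomic} when its non-negative combinations are exactly the elements with non-negative Laurent coefficients in every cluster \cite{SZ}. Dupont and Thomas \cite{DT} determined the atomic basis for polygons and annuli. Its elements are families of non-crossing curves, in which $k$ parallel loops are replaced by a Chebyshev polynomial of degree $k$. These \emph{bracelets} make sense on every surface \cite{FG,MSW,Thu}, and the reason for their atomicity is now understood. Gross, Hacking, Keel and Kontsevich attach to a seed a scattering diagram, and define theta functions by counting broken lines in it \cite{GHKK}; see \cite{DM} for the quantum case. Theta functions are atomic for the charts of the diagram \cite{Man}. Finally, Mandel and Qin \cite{MQ} proved that bracelets are theta functions on surfaces with marked points or punctures, up to a correction for notched arcs on the once-punctured torus. Bousseau \cite{Bou} had earlier treated the four-punctured sphere and the once-punctured torus.

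The general theory starts from an ideal triangulation, and a closed surface has none. Its skein algebra still has a basis of bracelets. But there is no seed, the Laurent expansions of \cite{BW,Mul} are not defined, and to our knowledge there has been no scattering diagram with which to compare the bracelets. The results available in genus at least two are of a different kind: leading terms of products \cite{PS,BKL}, an embedding in a localised quantum torus \cite{DS}, positivity of the bracelets in the classical limit \cite{Thu}, and positivity of another basis, the bands \cite{Que}. On the other hand, physics predicts Laurent expansions attached to foliations, with wall-crossing between them \cite{GMN,NY}, and Haiden \cite{Hai} has shown that counts of saddle connections and cylinders on a closed surface obey a wall-crossing formula.

In this article we construct the missing structure. Generic measured laminations take the place of clusters. We attach a quantum trace to each of them, find all the walls and their functions, and identify the bracelets with the resulting theta functions. The walls are modelled on the quadrilateral and on the annuli with at most two marked points on each boundary component, that is, on the smallest cases of \cite{DT}. The results are algebraic: we do not study the convergence of the series involved, or their enumerative meaning.

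The rest of this section states the results. Section \ref{s:products} studies products of multicurves close to a given lamination. Sections \ref{s:traces}, \ref{s:walls} and \ref{s:theta} treat the traces, the walls and the theta functions in turn, and Section \ref{s:example} lists the wall functions in genus two.

\subsection{Skein algebras and laminations}
Throughout, $\Sigma$ is a closed connected oriented surface of genus $g\geq2$, $R=\Z[A^{\pm1}]$ and $R_+=\Z_{\geq0}[A^{\pm1}]$. The \emph{skein algebra} $\Sk$ is spanned over $R$ by the framed links in $\Sigma\times[0,1]$, multiplied by stacking. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial circle equals $-A^2-A^{-2}$. The \emph{multicurves}, that is, the isotopy classes of finite unions of disjoint essential simple closed curves, form a basis \cite{Prz}. Define $T_k$ by $T_k(t+t^{-1})=t^k+t^{-k}$. If $\mu$ consists of $k_i\geq1$ copies of distinct curves $\gamma_i$, its \emph{bracelet} is
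$$b_\mu=\prod_i T_{k_i}(\gamma_i).$$
The bracelets form a second basis.

Let $\ML$ be the space of measured laminations, and $i$ the intersection number. Fix a finite set $F$ of simple closed curves such that $\lambda\mapsto(i(\lambda,y))_{y\in F}$ embeds $\ML$ in $\R^F$. Then $\ML$ is a topological manifold of dimension $6g-6$, and a finite union of rational polyhedral cones of that dimension, in each of which the multicurves are the points of a lattice \cite{FLP,PH}. Sums and differences are taken in $\R^F$. We order $\R^F$ coordinatewise, and write $\deg n$ for the sum of the coordinates of $n$. The set $F$ only serves for bookkeeping: the coefficients, walls and broken lines below do not depend on it.

The \emph{corank} of $\lambda\in\ML$ is $6g-6$ minus the dimension of the $\Q$-span of its coordinates. We call $\lambda$ \emph{generic} if its corank is zero. Near such a point, $\ML$ is a linear space and the multicurves are the points of a lattice $\Lambda_\lambda$. This lattice carries Thurston's skew form $\omega$, whose sign is fixed by Lemma \ref{l:monomial}. For a lattice $\Lambda\subset\Z^F$ with a skew form $\omega$, let $\widehat\T(\Lambda)$ be the algebra of series $\sum_{n\in\Lambda}c_nz^n$ over $R$ whose support is bounded above, with
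$$z^nz^{n'}=A^{\omega(n,n')}z^{n+n'}.$$
A statement holds \emph{for $\mu\to\lambda$} if it holds for all multicurves $\mu$ of sufficiently large degree whose ray is sufficiently close to that of $\lambda$.

\subsection{Quantum traces}
On a marked surface, the Laurent expansion of an element is found by multiplying it by a high power of a triangulation \cite{Mul,Le}. On a closed surface we multiply by a long multicurve instead.

\begin{theorem}\label{t:trace}
Let $\lambda$ be generic. For $x\in\Sk$ and $n\in\Lambda_\lambda$ there is $c_n(x;\lambda)\in R$ such that, for $\mu\to\lambda$, the coefficient of the multicurve $\mu+n$ in $x\mu$ is $A^{\omega(n,\mu)}c_n(x;\lambda)$. The map
$$\Tr_\lambda:\Sk\to\widehat\T(\Lambda_\lambda),\qquad x\mapsto\sum_nc_n(x;\lambda)z^n$$
is an algebra homomorphism.
\end{theorem}

The definition does not involve bracelets, and it is equivariant under the mapping class group.

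\subsection{Walls}\label{ss:walls}
A \emph{wall point} is a lamination $\lambda$ of corank one whose complement is not a union of ideal triangles. By Lemma \ref{l:types}, there are two types.
\begin{enumerate}
\item[\textbf{(S)}] The complement of $\lambda$ consists of ideal triangles and $e$ ideal quadrilaterals. Either $e=1$, or else $e=2$, $g=2$ and $\lambda$ is orientable.
\item[\textbf{(C)}] There is exactly one closed leaf $\alpha$. After deleting it, the complement consists of ideal triangles and an annulus with core $\alpha$. Each end of the annulus either has one spike, or has two spikes and bounds a one-holed torus with an orientable lamination. Ends of the second kind are called \emph{toral}, and $e$ is their number.
\end{enumerate}

Near $\lambda$, the space $\ML$ is the union of two closed half-spaces $H^\pm$, the \emph{sides}, meeting along the only rational hyperplane through $\lambda$. Let $\Lambda^\pm$ be their lattices and $\Lambda^0$ that of the hyperplane. The \emph{height} is the linear form on $\Lambda^\pm$ which counts the strands of a multicurve along a diagonal of one quadrilateral in type (S), and its intersections with $\alpha$ in type (C). It vanishes on $\Lambda^0$. In Section \ref{s:walls} we write down an isomorphism $\pi:\Lambda^-\to\Lambda^+$ which fixes $\Lambda^0$ and changes the sign of the height.

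Let $n_0\in\Lambda^0$ be the alternating sum of the sides of a quadrilateral in type (S), and $n_0=\alpha$ in type (C). Put $\phi_k(Z)=\prod_{i=1}^k(1+A^{2(k+1-2i)}Z)$. The \emph{wall function} in height $k$ is
\begin{equation}\label{e:f}
f_k(Z)=\sum_{j\geq0}f_{k,j}Z^j=
\begin{cases}
\phi_k(Z)^e&\text{in type (S)},\\[2mm]
\dfrac{\phi_{k/2}(Z)^{2e}}{\phi_k(-A^2Z^2)\,\phi_k(-A^{-2}Z^2)}&\text{in type (C)}.
\end{cases}
\end{equation}
In type (C) the height is even if $e>0$, and the numerator is $1$ if $e=0$. Note that $f_{k,j}\in R_+$.

\begin{theorem}\label{t:wall}
Let $\lambda$ have corank one and let $x\in\Sk$. If $\lambda$ is not a wall point, each coefficient $c_n(x;\cdot)$ is constant on the generic points near $\lambda$. If $\lambda$ is a wall point, it has a constant value $c_n^\pm(x)$ on the generic points of $H^\pm$ near $\lambda$. We have $c_n^+(x)=c_n^-(x)$ for $n\in\Lambda^0$, and
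\begin{equation}\label{e:cross}
c_n^+(x)=\sum_{j\geq0}f_{k,j}\,c^-_{\pi^{-1}(n)+jn_0}(x)
\end{equation}
for $n\in\Lambda^+$ of height $-k<0$. The same holds with the two sides exchanged.
\end{theorem}

\subsection{Theta functions and the atomic basis}
Consider a path which reaches a wall point from $H^+$ with velocity $n\in\Lambda^+$ of height $-k<0$. Its \emph{exits} are the vectors $\pi^{-1}(n)+jn_0$ with $f_{k,j}\neq0$, and the \emph{multiplicity} of such an exit is $f_{k,j}$.

\begin{defi}
A \emph{broken line} from a generic lamination $\lambda$ is a continuous path $\beta:[0,\infty)\to\ML$ with finitely many linear pieces, such that:
\begin{itemize}
\item[\textbf{(L1)}] $\beta(0)=\lambda$ and $\beta'(0)\in\Lambda_\lambda$;
\item[\textbf{(L2)}] the velocity changes only at wall points;
\item[\textbf{(L3)}] at every wall point on $\beta$, the outgoing velocity is an exit for the incoming one.
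\end{itemize}
We write $\mult(\beta)$ for the product of the multiplicities of these exits.
\end{defi}

We will see that the multiplicity is $1$ whenever the velocity does not change, so that the product is finite, and that the final velocity $\beta'(\infty)$ is a multicurve. These are the broken lines of \cite{GHKK}, traversed backwards. Our main result is the following.

\begin{theorem}\label{t:theta}
For every multicurve $\nu$ and every generic lamination $\lambda$,
$$\Tr_\lambda(b_\nu)=\sum_\beta\mult(\beta)\,z^{\beta'(0)},$$
where $\beta$ runs over the broken lines from $\lambda$ with $\beta'(\infty)=\nu$. Finitely many broken lines contribute to each coefficient.
\end{theorem}

Call $x\in\Sk$ \emph{positive} if $\Tr_\lambda(x)$ has coefficients in $R_+$ for every generic $\lambda$, and let $\Sk^+$ be the cone of positive elements.

\begin{theorem}\label{t:atomic}
The bracelets form the atomic basis of $\Sk$, that is,
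$$\Sk^+=\bigoplus_\nu R_+b_\nu.$$
The coefficient of $b_\rho$ in $b_\mu b_\nu$ is
$$\sum_{\beta_1,\beta_2}A^{\omega(\beta_1'(0),\beta_2'(0))}\mult(\beta_1)\mult(\beta_2).$$
Here $\beta_1,\beta_2$ are broken lines from a generic point $\lambda+t\rho$, with final velocities $\mu,\nu$ and with $\beta_1'(0)+\beta_2'(0)=\rho$. The point $\lambda$ is any generic point of one of the cones containing $\rho$, and $t$ is sufficiently large.
\end{theorem}

The last formula is subtraction-free, in agreement with the positivity conjectured by D.~Thurston \cite{Thu}.

\section{Products near a lamination}\label{s:products}

If a link diagram meets a simple closed curve $y$ in $m$ points, so does each of its smoothings. Hence all multicurves $\rho$ in its expansion, and all bracelets $b_\rho$, satisfy $i(\rho,y)\leq m$. In particular,
\begin{equation}\label{e:bound}
b_\rho\text{ occurs in }b_\mu b_{\mu'}\ \Longrightarrow\ \rho\leq\mu+\mu'.
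\end{equation}
We write $x\equiv_dx'$ if $x-x'$ is a combination of bracelets of degree at most $d$. We use the same notation for series.

\subsection{Laminations of corank at most one}
The following count is parallel to the classification of homologous saddle connections in \cite{MZ}. We use the standard theory of train tracks \cite{PH} freely.

\begin{lem}\label{l:types}
The complement of a generic lamination is a union of ideal triangles. Every wall point is of type \textup{(S)} or \textup{(C)}.
\end{lem}

\begin{proof}
Let $\lambda$ have corank at most one, and let $\lambda'$ be obtained by deleting its closed leaves. A weighted multicurve has corank at least $3g-3$, so $\lambda'$ is not empty. Let $\tau$ be a trivalent train track neighbourhood of $\lambda'$ whose components and complementary regions correspond to those of $\lambda'$. Say that a region $P$ has genus $g_P$, has $r_P$ boundary components and $c_P$ cusps, and contains $s_P$ closed leaves.

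The solutions of the switch conditions form a rational space of dimension $\frac12\sum c_P+o$, where $o$ is the number of orientable components of $\tau$. The coordinates of $\lambda$ are rational combinations of its measures on $\tau$ and on the closed leaves. Since $2-2g=\sum(\chi(P)-c_P/2)$, the corank is at least
$$\sum_P\big(c_P-3\chi(P)-s_P\big)-o.$$
For a disc, the summand is $c_P-3$. Otherwise it is $(2m_P-s_P)+(c_P-r_P)$, where $m_P=3g_P-3+2r_P$. Here $s_P\leq m_P$, and $m_P\geq1$ with equality only for an annulus.

Define the \emph{excess} of a boundary component of $\tau$ as its number of cusps, minus $3$ if it bounds a disc region and minus $1$ otherwise. Let $E$ be the total excess of a component of $\tau$, and let $\epsilon$ be $1$ if that component is orientable and $0$ if not. The bound becomes
$$\sum_{P\text{ not a disc}}(2m_P-s_P)+\sum_{\text{components of }\tau}(E-\epsilon).$$
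An orientable component has an even number of cusps on each boundary component, so each of these has odd excess, and $E\geq1$. If $E=1$, there is a single boundary component, with two or four cusps. The Euler characteristic is then odd and equals minus half the number of cusps. So there are two cusps and the component fills a one-holed torus.

Thus all terms are non-negative. If some region is not a disc, it is an annulus containing a closed leaf and all other terms vanish. This is type (C). If all regions are discs, $\tau$ is connected. Then $E=0$, or $E=1$ and $\tau$ is not orientable, or $E=2$ and $\tau$ is orientable. In the last case there are two quadrilaterals and no other region, so $g=2$. The bound is positive unless all regions are triangles.
\end{proof}

If $\lambda$ has corank at most one and is not a wall point, then $\ML$ is a linear space near $\lambda$. We call this space the only \emph{side} at $\lambda$.

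\subsection{A product formula}\label{ss:adapted}
Keep $\lambda,\lambda',\tau$ as above, and fix a large integer $N$. Represent $F$ and $\lambda$ by geodesics, and view $\tau$ as a union of thin rectangles, its branches, foliated by ties. We choose $\tau$ so that $F$, after a small isotopy, meets it in ties, and \emph{each third of each branch contains at least $N$ of these ties}. This is possible because $\lambda'$ has no closed leaves and $F$ fills $\Sigma$. Indeed, the rectangles of first return to short transversals are arbitrarily long. Unzipping the cusps along their spikes, to widely different depths, makes the track trivalent and keeps all branches long.

Let $P$ now be the closure of the whole complement of $\tau$. At a switch, the end of the large branch is divided into three blocks: the ends of the two small branches and, between them, an interval of $\partial P$ which we call a cusp. Taking the cusps as marked points makes $P$ an unpunctured marked surface.

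We recall Muller's skein algebra $\Sk(P)$ \cite{Mul}. It has a basis over $\Z[A^{\pm1/2}]$ consisting of the simple multicurves $\xi$ of $P$. These may contain arcs between cusps, including boundary arcs. To multiply two of them, one superposes them, resolves the crossings and discards the diagrams with a contractible arc. One then multiplies by $A^{\pm1/2}$, according to their order, for each pair of ends at a common cusp which come from different factors. For each triangulation $\Delta$, the algebra embeds in a quantum torus, and the multicurves supported on $\Delta$ become monomials $z^m$. The expansion of every simple multicurve is \emph{bar-invariant}: its coefficients are fixed by $A^{1/2}\mapsto A^{-1/2}$. If $x\in\Delta$ is a diagonal of a quadrilateral with consecutive sides $a,b,c,d$, the other diagonal is
\begin{equation}\label{e:flip}
z^{a+c-x}+z^{b+d-x}.
\end{equation}

Let $w$ assign non-negative integers to the branches, so that at each switch the value on the large branch is the sum of the values on the small branches and the number of ends of $\xi$. Joining $\xi$ to $w$ parallel strands in the branches gives a curve system $\<w,\xi\>$. We extend this notation linearly in $\xi$. Boundary arcs of $\xi$ can be pushed into $\tau$, which changes $w$.

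For $\mu\to\lambda$, we can write $\mu=\<w,\xi\>$ in minimal position with $F$. Indeed, a Hausdorff limit of the geodesics $\mu$ is a lamination containing $\lambda$. So $\mu$ is transverse to the ties and reaches $\tau$ through the spikes, and an isotopy along the ties puts it in this form. A component running through $\tau$ has degree at least $N$, so that
\begin{equation}\label{e:bracelet}
b_\mu\equiv_{\deg\mu-N}\<w,b_\xi\>,
\end{equation}
where $b_\xi$ is obtained by applying Chebyshev polynomials to the closed components of $\xi$.

\begin{lem}\label{l:product}
There is a skew bilinear form $\Omega$ such that, for $\mu=\<w,\xi\>$ and $\mu'=\<w',\xi'\>$ in minimal position with $F$,
$$\<w,\xi\>\<w',\xi'\>\equiv_{\deg\mu+\deg\mu'-N}A^{\Omega(w,w')}\<w+w',\xi\xi'\>.$$
\end{lem}

\begin{proof}
Superpose the two diagrams so that every crossing lies in $P$ or in the middle third of a branch. Each middle third then carries a braid. In the Temperley--Lieb algebra, a braid is $A^{\text{writhe}}$ times the identity plus a combination of diagrams with a turnback. An innermost turnback can be retracted through the adjacent third of the branch. This removes at least $2N$ intersections with $F$, so these terms can be ignored. The same applies to the terms with a contractible arc that appear when the crossings in $P$ are resolved. What remains is $\<w+w',\xi\xi'\>$, up to a power of $A$.

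To find this power, consider on a tie the pairs formed by a strand of $\mu$ and a strand of $\mu'$. Let $\iota$ be the number of pairs with the first strand on the left, minus the number with the first strand on the right. A crossing changes $\iota$ by $\pm2$, according to its sign. So the writhe in a branch is half the change of $\iota$ along it. At a switch, the value of $\iota$ on the large branch is the sum of its values on the three blocks, plus a skew bilinear expression in the sizes of the blocks. These sizes are linear in $w$ and $w'$. Hence the total writhe is a skew bilinear form $\Omega(w,w')$ plus half the signed sum of the values of $\iota$ at the cusps. The latter is the exponent which enters the product of $\Sk(P)$.
\end{proof}

\subsection{Products on one side}\label{ss:sides}
We describe the multicurves $\<w,\xi\>$ close to $\lambda$, with boundary arcs pushed into $\tau$. The cusps of an oriented component of $\tau$ are either incoming or outgoing, and the switch conditions force $\xi$ to have equally many ends at the two kinds.
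\begin{itemize}
\item If $\lambda$ is not a wall point, $\xi$ is empty.
\item In type (S), $\xi$ consists of $k$ copies of one diagonal in each quadrilateral. If $e=2$, the diagonal in the first quadrilateral determines that in the second. The two choices give the two sides.
\item In type (C), $\xi$ has equally many ends at the two cusps of a toral end. This excludes peripheral arcs. So $\xi$ consists either of many copies of $\alpha$, or of $k>0$ \emph{bridging} arcs, which cross the annulus and twist many times. The direction of twisting gives the side.
\end{itemize}
Thus the multicurves on one side are carried by a fixed track. It is obtained from $\tau$ by adding diagonals, or by adding $\alpha$ and branches spiralling on to it. The measures on this track are rational piecewise linear functions on $\ML$. They are linear on the side near $\lambda$, because at most one rational hyperplane passes through $\lambda$. So adding measures agrees with adding in $\R^F$.

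\begin{lem}\label{l:monomial}
Let $H$ be a side at $\lambda$, with lattice $\Lambda$. There is a skew form $\omega$ on $\Lambda$ such that, for every $N$ and for $\mu,\mu'\to\lambda$ in $H$,
$$b_\mu b_{\mu'}\equiv_{\deg\mu+\deg\mu'-N}A^{\omega(\mu,\mu')}b_{\mu+\mu'}.$$
\end{lem}

\begin{proof}
Except in type (C), $\xi$ and $\xi'$ are supported on a common triangulation, and the statement follows from \eqref{e:bracelet} and Lemma \ref{l:product}. When $\xi$ and $\xi'$ are empty, $\omega=\Omega$ is Thurston's form, up to sign.

In type (C), let $k=i(\mu,\alpha)$ and $k'=i(\mu',\alpha)$. Let $D$ be the Dehn twist along $\alpha$, in the direction for which $D\mu=\mu+k\alpha$ on $H$. If $b_\rho$ occurs in $b_\mu b_{\mu'}$, then \eqref{e:bound}, applied after twisting by $D^{-N}$, gives
\begin{align*}
\deg\rho&\leq\deg D^{-N}\rho+N\,i(\rho,\alpha)\deg\alpha\\
&\leq\deg\mu+\deg\mu'-N\big(k+k'-i(\rho,\alpha)\big)\deg\alpha.
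\end{align*}
So in Lemma \ref{l:product} we can ignore all terms with fewer than $k+k'$ bridging arcs.

If $k,k'>0$, then $\xi\cup\xi'$ is a braid in the annulus, and only its smoothing without turnbacks remains. This gives $\mu+\mu'$.

Suppose that $k>0=k'$, so that $b_{\xi'}=T_j(\alpha)$ with $j$ large. Up to ignored terms, multiplication by $\alpha$ is the sum of two mutually inverse operators, which twist the $k$ arcs by one step in either direction and multiply by $A^{\pm k}$. Hence $T_j(\alpha)$ gives two terms. One is $\mu+\mu'$. The other is twisted by $j$ steps in the opposite direction. It is also a smoothing of the union of $\mu-N\alpha$ and $\mu'-N\alpha$, so it can be ignored. The case $k=0<k'$ is the mirror image. For $k=k'=0$, use $T_jT_{j'}=T_{j+j'}+T_{|j-j'|}$.

In each case the exponent of $A$ is $\Omega(w,w')$ plus the algebraic intersection number of $\xi$ and $\xi'$. Here the arcs are oriented across the annulus, $\alpha$ is oriented along the spiral, and common endpoints count for one half. This exponent is bilinear. Finally, $\omega$ does not depend on $N$, since it can be read from the coefficient of $b_{\mu+\mu'}$.
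\end{proof}

\section{Proof of Theorem \ref{t:trace}}\label{s:traces}

We construct a trace for each side $H$ at each point $\lambda$ of corank at most one. We say that $\mu\to\lambda$ \emph{inside} $H$ if, moreover, $\mu$ is sufficiently far from the boundary of $H$.

\begin{prop}\label{p:trace}
There is an algebra homomorphism $\Tr^H:\Sk\to\widehat\T(\Lambda)$, written $x\mapsto\sum c^H_n(x)z^n$, such that for all $x$ and $d$, and for $\mu\to\lambda$ inside $H$,
\begin{equation}\label{e:trace}
x\,b_\mu\equiv_{\deg\mu-d}\sum_{\deg n>-d}A^{\omega(n,\mu)}c^H_n(x)\,b_{\mu+n}.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(a)] $c^H_n(b_\nu)=0$ unless $n\leq\nu$.
\item[(b)] For every $N$, we have $\Tr^H(b_\nu)\equiv_{\deg\nu-N}z^\nu$ for $\nu\to\lambda$ in $H$.
\item[(c)] For fixed $x$ and $n$, we have $c_n(x;\lambda_1)=c^H_n(x)$ for all generic $\lambda_1\in H$ close enough to $\lambda$.
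\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{e:bound}, the terms $b_\rho$ of $xb_\mu$ have $\rho-\mu$ bounded above in terms of $x$. So for the terms of degree greater than $\deg\mu-d$, the vector $\rho-\mu$ lies in a finite set independent of $\mu$. For $\mu\to\lambda$ inside $H$, these $\rho$ also tend to $\lambda$ inside $H$. Thus \eqref{e:trace} holds with coefficients $c_n(\mu)$ which may depend on $\mu$.

Take a second such multicurve $\mu'$, and apply Lemma \ref{l:monomial} with $N$ large in terms of $x$ and $d$. Modulo degree $\deg\mu+\deg\mu'-d$, we get
$$A^{\omega(\mu,\mu')}x\,b_{\mu+\mu'}\equiv(x\,b_\mu)b_{\mu'}\equiv\sum_nA^{\omega(n,\mu)+\omega(\mu+n,\mu')}c_n(\mu)\,b_{\mu+\mu'+n}.$$
Therefore $c_n(\mu)=c_n(\mu+\mu')$, and by symmetry this equals $c_n(\mu')$. This defines $c_n^H(x)$.

Applying \eqref{e:trace} twice to $x(x'b_\mu)$ gives
$$c^H_m(xx')=\sum_{n+n'=m}A^{\omega(n,n')}c^H_n(x)\,c^H_{n'}(x'),$$
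so $\Tr^H$ is a homomorphism. Property (a) follows from \eqref{e:bound}, and (b) from Lemma \ref{l:monomial}.

If $\lambda$ is generic, \eqref{e:bracelet} shows that bracelets may be replaced by multicurves in \eqref{e:trace}. So $c_n^H(x)=c_n(x;\lambda)$, and Theorem \ref{t:trace} is proved. In general, the multicurves tending to $\lambda_1$ compute both sides of (c), with the same form $\omega$.
\end{proof}

\section{Proof of Theorem \ref{t:wall}}\label{s:walls}

The statements about constant values are Proposition \ref{p:trace}(c). Let $\lambda$ be a wall point and write $\Tr^\pm$ for $\Tr^{H^\pm}$. The main step is to expand the bracelets of one side in the trace of the other.

\begin{prop}\label{p:opposite}
Let $n\in\Lambda^-$ have height $k>0$. For every $N$ and for $\mu\to\lambda$ in $\Lambda^0$,
$$\Tr^+(b_{\mu+n})\equiv_{\deg(\mu+n)-N}\sum_jf_{k,j}\,z^{\mu+\pi(n)-jn_0}.$$
\end{prop}

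Choose $\tau$ as in Section \ref{ss:adapted}, and write $\nu=\mu+n=\<w,\xi\>$. Let $\Delta$ be a triangulation of $P$ which supports multicurves of $H^+$ using all its interior arcs. Let $m$ be an integer combination of arcs of $\Delta$ which satisfies the switch conditions with $w$. Pushing boundary arcs into $\tau$ gives a vector $(w,m)\in\Lambda^+$. By Lemma \ref{l:product}, the form $\omega$ on such vectors is the sum of $\Omega$ and the form of the quantum torus of $\Delta$.

Let $\xi=\sum L_mz^m$ be the expansion in $\Delta$. Take $\mu'=\<w',\xi'\>$ close to $\lambda$, where $\xi'$ contains each interior arc of $\Delta$ many times. Then $\xi\xi'$ is a combination of multicurves supported on $\Delta$, and Lemma \ref{l:product} gives
\begin{equation}\label{e:laurent}
b_\nu b_{\mu'}\equiv_{\deg\nu+\deg\mu'-N}\sum_mA^{\omega((w,m),\mu')}L_m\,b_{\mu'+(w,m)}.
\end{equation}
Comparing with \eqref{e:trace}, we see that $\Tr^+(b_\nu)$ is computed by Laurent expansions in $P$. The vectors $\pi(n)$ and $n_0$ found below do not change when $\tau$ is unzipped further, so they do not depend on $N$.

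\subsection{Type (S)}
Let $x$ be the diagonal on the side $H^+$ and $y$ the other diagonal. With the notation of \eqref{e:flip}, put $n_0=a+c-b-d$, and let $\pi$ replace $y$ by $a+c-x$ in each quadrilateral. The form of the quantum torus takes the value $\pm2$ on $(x,n_0)$, and $n_0$ commutes with the sides. So the quantum binomial theorem gives
$$y^k=\sum_j\big(\text{coefficient of $Z^j$ in }\phi_k\big)\,z^{k(a+c-x)-jn_0}.$$
By \eqref{e:laurent}, this proves the proposition for $e=1$.

If $e=2$, the track is oriented. The sides of each quadrilateral lie alternately on its left and on its right, and each branch has one left and one right side. So the two alternating sums agree up to sign in $\Lambda^+$, and we may name the sides so that both equal $n_0$. The expansion is then $\phi_k^2$. \hfill\qed

\subsection{Type (C)}
The triangles play no role, so let $P$ denote the annulus and $M$ its set of cusps. Orient bridging arcs from one fixed boundary component to the other. The bridging arcs of a triangulation without peripheral arcs form a basis of $H_1(P,M)$, and their commutation is given by the algebraic intersection form. Hence all these triangulations have the same quantum torus $\T$. Its lattice is generated by $H_1(P,M)$ and by independent symbols for the boundary arcs.

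Let $D$ be as in Lemma \ref{l:monomial} for the side $H^+$. Put $Q=z^\alpha$ and $Z=Q^{-1}$, with $\alpha$ oriented so that $D$ adds $\alpha$ to the class $[x]$ of a bridging arc $x$. Give height $1$ to bridging arcs and height $0$ to boundary arcs. After replacing $A$ by $A^{-1}$ if necessary, which does not affect \eqref{e:f}, we have
$$Qz^m=A^{2\hgt(m)}z^mQ.$$
For a series $h=\sum h_pz^p$ we write $z^m*h=\sum h_pz^{m+p}$.

\medskip\noindent\emph{Step 1. The limit of the expansions.}
Fix a linear form on the lattice of $\T$, called the \emph{order}, equal to $1$ on $\alpha$ and $0$ on the boundary arcs. Complete $\T$ in the direction of negative order. Let $\Delta$ be a triangulation by bridging arcs. If both ends are toral, choose it so that its triangles are based alternately on the two ends. Then $\Delta$ supports multicurves of $H^+$ using all its arcs. Let $\kappa_t:\Sk(P)\to\T$ be the expansion in $D^t\Delta$.

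Any two triangulations by bridging arcs are related by flips in quadrilaterals with two bridging sides and two boundary sides. Apply $D^t$ to such a flip. In \eqref{e:flip}, the term with the bridging sides is the monomial of the homology class of the new arc. The other term has relative order $-2t+O(1)$. So for each bridging arc $x$, the expansion $\kappa_t(D^tx)$ is $z^{[x]+t\alpha}$ up to relative order $-2t+O(1)$.

Applying this to the arcs of $D\Delta$, we see that $\kappa_t(\xi)$ and $\kappa_{t+1}(\xi)$ agree up to relative order $-2t+O(1)$. Thus $\kappa_t$ converges to a homomorphism $\kappa$, which is bar-invariant on simple multicurves, and
\begin{equation}\label{e:limit}
\kappa(D^tx)=z^{[x]+t\alpha}\quad\text{up to relative order }-2t+O(1).
\end{equation}
In \eqref{e:laurent} for $D^t\Delta$, we can let $\mu'\to\lambda$ inside $H^+$ as $t\to\infty$. Therefore, modulo degree $\deg\nu-N$, the series $\Tr^+(b_\nu)$ is obtained from $\kappa(\xi)$ by the substitution $z^m\mapsto z^{(w,m)}$.

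\medskip\noindent\emph{Step 2. A single arc.}
Let $x$ be a bridging arc, $x_j=D^jx$ and $X=z^{[x]}$. Let $u$ and $v$ be the arcs which go once around the annulus from the two endpoints of $x$. They commute with $\alpha$ and with every $x_j$. The skein relations give
\begin{gather*}
\alpha x_j=Ax_{j+1}+A^{-1}x_{j-1},\qquad x_j\alpha=A^{-1}x_{j+1}+Ax_{j-1},\\
x_1x_0=A^2x_0x_1,\qquad x_1x_{-1}=A^2x_0^2+uv.
\end{gather*}
Letting $j\to\infty$ in the first relation, \eqref{e:limit} gives $\kappa(\alpha)=Q+Q^{-1}$. Put $s(Q)=Q-Q^{-1}$, which is invertible in the completion. Solving the first recurrence and using \eqref{e:limit} again, we obtain
\begin{equation}\label{e:split}
\kappa(x_j)=(A^{-1}Q)^jX+(AQ)^{-j}Y
\end{equation}
for some series $Y$. The second recurrence shows that $Y$ is homogeneous of height $-1$. So the part of height zero of $\kappa(x_ix_j)$ is $(A^{-1}Q)^{i-j}XY+(AQ)^{j-i}YX$. In height zero, the last two relations become
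$$s(A^{-2}Q)\,XY=s(A^2Q)\,YX,\qquad Q\,s(A^{-2}Q)\,XY-Q^{-1}s(A^2Q)\,YX=\kappa(uv).$$
Hence $s(Q)\,s(A^{-2}Q)\,XY=\kappa(uv)$. Equivalently,
\begin{equation}\label{e:Y}
Y=A^2X^{-1}\kappa(uv)\,Z^2h(AZ),\qquad h(Z)=\frac1{(1-A^2Z^2)(1-A^{-2}Z^2)}.
\end{equation}
For $m$ of height $-1$, we have $z^mh(AZ)=z^m*h(Z)$.

At an end with one cusp, $u$ is a boundary arc and $\kappa(u)$ is a monomial. At a toral end, let $a,b$ be the boundary arcs. Let $x'_j$ be the arc from the other cusp which lies between $x_j$ and $x_{j+1}$ and shares their far endpoint. Up to powers of $A$ in each term, $ux_j'=ax_{j+1}+bx_j$. By \eqref{e:limit} and bar-invariance, $\kappa(u)$ is therefore of the form
$$z^m*(1+y),\qquad y=z^{b-a-\alpha}.$$
For the other cusp of this end, $a$ and $b$ are exchanged. The monomials $y$ commute with one another and with $Z$.

Let $\pi$ replace each bridging arc $x$ by the exponent of highest order in $Y$. By \eqref{e:Y}, this exponent is $-[x]-2\alpha$ plus a term depending additively on the endpoints of $x$. So $\pi$ is linear and changes the sign of the height. On $H^-$, adding $\alpha$ subtracts $\alpha$ from the homology class, so $\pi$ fixes $\Lambda^0$.

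\medskip\noindent\emph{Step 3. Several arcs.}
As $\mu\to\lambda$, we have $\xi=D^{-j}\xi_0$ with $j\to\infty$ and $\xi_0$ in a finite set. Up to a power of $A$, the series $\kappa(\xi)$ is a product of $k$ factors \eqref{e:split}. Its part of height $-k$ is the product of the $k$ terms containing $Y$. Every other term carries an additional factor $Z^{2j}$, and so has degree at most $\deg\nu-N$ for large $j$.

When $k$ elements $z^m*h(Z)$ of height $-1$ are multiplied, the series combine to give
$$\prod_{i=1}^kh(A^{k+1-2i}Z)=\frac1{\phi_k(-A^2Z^2)\,\phi_k(-A^{-2}Z^2)}.$$
The leading coefficient is a power of $A$, and it is $1$ by bar-invariance. This proves the proposition if $e=0$.

Suppose $e>0$. Pairing the $i$th arc with the $(i+k/2)$th in cyclic order, we split $\xi$ into $k/2$ pairs, each having one end at each cusp of each toral end. For one pair, the part of height $-2$ has the form
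$$z^m*\Big(h(AZ)\,h(A^{-1}Z)\prod_y(1+A^{\epsilon_y}y)\Big),$$
where $y$ runs over $2e$ distinct monomials of order $-1$. Bar-invariance forces $\epsilon_y=0$. The two boundary arcs $a,b$ of a toral end are the left and right sides of an oriented track, so each runs once along every branch. Thus $a=b$ in $\Lambda^+$, and each $y$ becomes $Z$. Moreover $a-b$ commutes with monomials having equally many ends at the two cusps, so we may make this substitution before multiplying the pairs. Each pair has height $-2$, and the $k/2$ factors $(1+Z)^{2e}$ combine to give $\phi_{k/2}(Z)^{2e}$. This proves Proposition \ref{p:opposite}. \hfill\qed

\subsection{End of the proof}
Fix $x$ and $d$, and let $\mu\to\lambda$ in $\Lambda^0$. As in Section \ref{s:traces},
$$x\,b_\mu\equiv_{\deg\mu-d}\sum_nA^{\omega(n,\mu)}\,a_n\,b_{\mu+n},$$
where $n$ runs over a finite set independent of $\mu$. Each $n$ either lies in $\Lambda^+$ and has height at least $0$, or lies in $\Lambda^-$ and has positive height.

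For $n$ of the second kind and $f_{\hgt(n),j}\neq0$, we have $\omega(\pi(n)-jn_0,\mu)=\omega(n,\mu)$. To see this, apply $\Tr^+$ to Lemma \ref{l:monomial} for the product $b_{\mu+n}b_\mu$ on $H^-$, and compare coefficients using Proposition \ref{p:opposite}.

Now apply $\Tr^+$ to the displayed congruence. By Proposition \ref{p:trace}(a),(b) and Proposition \ref{p:opposite}, we obtain after cancelling $z^\mu$
$$\Tr^+(x)\equiv_{-d}\sum_{\substack{n\in\Lambda^+\\ \hgt(n)\geq0}}a_nz^n+\sum_{\substack{n\in\Lambda^-\\ \hgt(n)>0}}a_n\sum_jf_{\hgt(n),j}\,z^{\pi(n)-jn_0}.$$
All exponents in the second sum have negative height. So $a_n=c_n^+(x)$ in the first sum. By symmetry, $a_n=c_n^-(x)$ for $n\in\Lambda^-$ of height at least $0$. Since $d$ is arbitrary, the terms of height zero and of negative height give the two formulas of Theorem \ref{t:wall}. \hfill\qed

\section{Proof of Theorems \ref{t:theta} and \ref{t:atomic}}\label{s:theta}

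As in \cite{GHKK}, we follow a coefficient along a ray and record its jumps. We need to control the exits, and the value at infinity.

\subsection{Technical lemmas}
Let $\lambda$ be generic and $n$ integral. The coordinates of $\lambda$ lie in the $\Q$-span of $t$ and the coordinates of $\lambda+tn$. So every point of this ray that lies in $\ML$ has corank at most one. The ray is transverse to the hyperplane of any wall point on it, and all but countably many of its points in $\ML$ are generic. An exit is again transverse to the hyperplane, so the next ray contains generic points. Thus broken lines never meet a point of corank two or more.

\begin{lem}\label{l:exits}
Let $n'$ be an exit for $n$ at a wall point.
\begin{enumerate}
\item[(a)] We have $n\leq n'$.
\item[(b)] If $n'=n$, its multiplicity is $1$.
\item[(c)] Let $H$ be a side at a point $\lambda$ of corank at most one. At the wall points in the interior of $H$ which are close enough to $\lambda$, every incoming velocity is one of its own exits.
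\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{p:opposite}, $z^{\mu+n}$ occurs in $\Tr^+(b_{\mu+n'})$, so (a) follows from Proposition \ref{p:trace}(a).

The exits lie on a line of direction $n_0\neq0$. If $n$ is one of them, then by (a) it is the first or the last. The extreme coefficients of $f_k$ are $1$, which gives (b).

In (c), both sides of the wall point lie in $H$. By Lemma \ref{l:monomial} at $\lambda$ with $N=1$, the monomial $z^{\mu+n}$ occurs in $\Tr^+(b_{\mu+n})$. By Proposition \ref{p:opposite}, $n$ is then an exit for $n$.
\end{proof}

The next lemma plays the part of the spiralling triangulations of \cite{DT}, and of the choice of base point in \cite{Man}.

\begin{lem}\label{l:infinity}
Let $\lambda$ be generic. Suppose that $\lambda_t=\lambda+tn$ lies in $\ML$ for all $t\geq0$, and that $n\in\Lambda_{\lambda_t}$ whenever $\lambda_t$ is generic. Then $n$ is a multicurve. For every multicurve $\nu$ and all sufficiently large $t$ with $\lambda_t$ generic, $c_n(b_\nu;\lambda_t)$ is $1$ if $\nu=n$ and $0$ otherwise.
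\end{lem}

\begin{proof}
For large $t$ the ray stays in one cone of $\ML$, so $n$ is a lattice point of that cone. The function $t\mapsto i(\lambda_t,\nu)$ has finitely many linear pieces, and its final slope is $i(n,\nu)$. So for large $t$ and $\mu\to\lambda_t$,
\begin{equation}\label{e:slope}
i(\mu+n,\nu)=i(\mu,\nu)+i(n,\nu).
\end{equation}

Let $\delta$ be a component of $\nu$, of multiplicity $k_\delta$. As $\lambda_t$ is generic, $m_\delta=i(\mu,\delta)$ is positive. The two constant smoothings of $\delta\cup\mu$ are $\sigma_\delta^{\pm1}\mu$, where $\sigma_\delta$ twists $\mu$ by one step along $\delta$, and they have coefficients $A^{\pm m_\delta}$. Every other smoothing has a turnback and meets $\delta$ fewer times. No smoothing increases the intersection with another component of $\nu$. Hence
$$b_\nu\,\mu=\sum_{\epsilon_\delta=\pm1}A^{\sum_\delta\epsilon_\delta k_\delta m_\delta}\prod_\delta\sigma_\delta^{\epsilon_\delta k_\delta}\mu+\big(\text{multicurves $\rho$ with }i(\rho,\nu)<i(\mu,\nu)\big).$$
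The displayed twists preserve the intersection with $\nu$. By \eqref{e:slope}, $\mu+n$ does not occur if $i(n,\nu)>0$, and otherwise it can only occur in the first sum.

Suppose then that $i(n,\nu)=0$. Take Dehn--Thurston coordinates \cite{PH} for a pants decomposition containing the components of $n$ and of $\nu$. In these coordinates $\sigma_\delta$ is a unit translation of one twist parameter. For large $t$ the ray is affine in them, and it converges projectively to $n$. So its direction fixes the intersection parameters, and changes each twist parameter by plus or minus the multiplicity of the corresponding curve in $n$. It follows that $\mu+n$ occurs in the first sum exactly when $\nu=n$, and then for a single choice of signs.

In that case $c_n(b_\nu;\lambda_t)$ is a power of $A$ whose exponent is linear in $\mu$. It is also independent of $\mu$, so it equals $1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:theta}}
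Fix $\nu$. We allow a broken line to start at a wall point, with a velocity of positive height on one side, and we then use the coefficients of that side. We prove that $c_n(b_\nu)$, at any starting point, is the sum of the multiplicities of the broken lines with initial velocity $n$ and final velocity $\nu$, and that these are finite in number.

If $n\not\leq\nu$, the coefficient vanishes by Proposition \ref{p:trace}(a), and there are no such broken lines by Lemma \ref{l:exits}(a). We may therefore use descending induction on $\deg n$.

Follow the ray $\lambda+tn$ for as long as $n$ is one of its own exits at each wall point. The ray passes through all other points, since $\ML$ is linear there. By Lemma \ref{l:exits}(c) and the closedness of $\ML$, it either continues for ever, or stops at a first wall point where $n$ is not an exit.

Let $c(t)=c_n(b_\nu;\lambda+tn)$ for generic $t$. By Theorem \ref{t:wall}, this function has finitely many jumps on each bounded interval, all at wall points. At a wall point $t$, formula \eqref{e:cross} and Lemma \ref{l:exits}(b) give
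$$c(t^-)=c(t^+)+J(t),$$
where the term $c(t^+)$ is omitted if the ray stops. Here $J(t)$ is the sum, over the exits $n'\neq n$, of the multiplicity of $n'$ times the coefficient $c_{n'}(b_\nu)$ on the far side. These exits have $\deg n'>\deg n$, and only finitely many satisfy $n'\leq\nu$. So by induction, $J(t)$ is the sum of the multiplicities of the finitely many broken lines with final velocity $\nu$ which first bend at time $t$. Multiplicities are non-zero elements of $R_+$, so there are no such broken lines when $J(t)=0$.

If the ray stops, adding up the jumps proves the claim. If it does not, Lemma \ref{l:infinity} shows that $c(t)$ is eventually constant, so there are again finitely many jumps. Its final value is $1$ if $n=\nu$ and $0$ otherwise, which is the contribution of the ray itself. This proves the claim and the theorem. \hfill\qed

\subsection{Proof of Theorem \ref{t:atomic}}
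By Theorem \ref{t:theta} and \eqref{e:f}, every bracelet is positive. Conversely, let $x=\sum a_\nu b_\nu$ and let $\rho$ be a multicurve. Choose a generic point $\lambda$ in one of the cones containing $\rho$. The ray $\lambda+t\rho$ stays in that cone. Since only finitely many $a_\nu$ are non-zero, Lemma \ref{l:infinity} gives
$$a_\rho=c_\rho(x;\lambda+t\rho)$$
for all large $t$ such that $\lambda+t\rho$ is generic. So $a_\rho\in R_+$ if $x$ is positive. Taking $x=b_\mu b_\nu$ and using Theorems \ref{t:trace} and \ref{t:theta} gives the formula for the structure constants. \hfill\qed

\section{An example in genus two}\label{s:example}

For $g=2$, Lemma \ref{l:types} leaves four kinds of wall points. In the least positive height, their functions are as follows.
$$\renewcommand{\arraystretch}{2.2}
\begin{array}{|l|c|c|}
\hline
\text{wall point}&k&f_k(Z)\\
\hline
\text{one quadrilateral}&1&1+Z\\
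\text{two quadrilaterals}&1&(1+Z)^2\\
\text{non-separating closed leaf}&1&\dfrac1{(1-A^2Z^2)(1-A^{-2}Z^2)}\\
\text{separating closed leaf}&2&\dfrac{(1+Z)^2}{(1-Z)^2(1-A^4Z^2)(1-A^{-4}Z^2)}\\[2mm]
\hline
\end{array}$$
The first line is an ordinary mutation. The third is the function on the central ray of the Kronecker scattering diagram \cite{GHKK,DM}. A broken line crossing this wall in height one may add $2j$ copies of the closed leaf to its first exit, with multiplicity $A^{2j}+A^{2j-4}+\dots+A^{-2j}$. In the last line both ends are toral, and they also allow an odd number of copies to be added.

\end{document}
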